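# Limit Law of the Pseudo-Critical Temperature in the Sherrington-Kirkpatrick Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting distribution of the pseudo-critical point of the Sherrington-Kirkpatrick (SK) model, defined as the first inverse temperature at which the mean square overlap of a sample reaches $cN^{-2/3}$. We prove that it fluctuates on the scale $N^{-1/3}$ and converges to an explicit functional $B_c$ of the Airy$_1$ point process. The limit is the same for Gaussian and binary couplings. Its high-temperature tail is $\exp[-\frac23(b+\sqrt c)^3+O(b)]$, and its low-temperature tail is $\exp[-(1+o(1))\,b^4\log b/(6c^2)]$. Hence the limit is not the Tracy-Widom distribution inferred from simulations, and does not agree with it on any half-line.

---

The SK model [1] has a spin-glass transition at inverse temperature $\beta=1$. In a sample of $N$ spins the transition is rounded, and its apparent position depends on the couplings. The law of this pseudo-critical point is a basic object in the finite-size scaling of disordered systems [2].

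Castellana and Zarinelli [3] related it to the Tracy-Widom (TW) law through the Thouless-Anderson-Palmer Hessian. Castellana, Decelle and Zarinelli [4] then defined the pseudo-critical point by a threshold on the mean square overlap. Their simulations gave a width exponent close to $1/3$ and a TW shape on the high-temperature side, for both Gaussian and binary couplings. Other simulations could not separate the TW law from a Gaussian [5].

Rigorous results near $\beta=1$ are recent. Du and Huang introduced a comparison with the spherical model [6] and found the limiting overlap law at $\beta=1$ [7]. They conjectured its extension to $\beta=1+bN^{-1/3}$. Cheng, Liu, Shao and Xu extended the free-energy comparison to near-critical temperatures [8]. Pei transferred the overlap law at $\beta=1$ to bounded symmetric couplings [9]. These works treat one temperature at a time. A threshold crossing requires control of all temperatures simultaneously, because the overlap of a sample is not known to be monotone in $\beta$.

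In this Letter we obtain that control, identify the law of the pseudo-critical point, and compute both of its tails.

Consider spins $S_i=\pm1$ with Hamiltonian $H=-\sum_{i<j}J_{ij}S_iS_j$ and $J_{ij}=\xi_{ij}/\sqrt N$. The $\xi_{ij}$ are IID, with $\mathbb E\xi=\mathbb E\xi^3=0$, $\mathbb E\xi^2=1$, and $\mathbb Ee^{\alpha|\xi|}<\infty$ for some $\alpha>0$. Let $q=N^{-1}\sum_iS_i^1S_i^2$ be the overlap of two replicas and $\langle\cdot\rangle_\beta$ the thermal average. Set
$$Q_N(\beta)=N^{2/3}\langle q^2\rangle_\beta,\qquad \beta_{\mathcal J}=\inf\{\beta\ge0:Q_N(\beta)\ge c_N\},\tag{1}$$
where $c_N\to c\in(0,\infty)$.

In [4], $c_N$ is the disorder average of $Q_N$ at a Binder-ratio estimate of the critical point. If $\beta=1$ itself is used, $c_N$ has a finite positive limit for Gaussian and binary couplings [7,9]. We do not analyze the Binder estimate, but our results hold for every $c$.

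Let $a_1<a_2<\cdots$ be the reflected Airy$_1$ process, so that $\chi=-a_1$ has the TW law of the Gaussian Orthogonal Ensemble (GOE). Put $r_k(z)=1/(z+a_k)$ and
$$G(z)=\lim_{\Lambda\to\infty}\Big[\sum_{a_k\le\Lambda}r_k(z)-\frac2\pi\sqrt\Lambda\Big],\qquad D(z)=\exp\int^zG .$$
Related renormalized sums and products appear in [10]. Integrating upward along any vertical line $\operatorname{Re}z>\chi$, define
$$f(b)=\int\frac{e^{bz/2}}{\sqrt{D(z)}}\frac{dz}i,\qquad m_k(b)=\frac1{f(b)}\int\frac{r_k(z)\,e^{bz/2}}{\sqrt{D(z)}}\frac{dz}i,\qquad Q(b)=\sum_km_k(b)^2.\tag{2}$$

**Theorem.**

(a) Almost surely $Q$ is analytic on $\mathbb R$ and increases strictly from $0$ to $\infty$. Thus $B_c=Q^{-1}(c)$ is well defined.

(b) The process $b\mapsto Q_N(1+bN^{-1/3})$ converges in law to $Q$, uniformly on compact sets, and
$$N^{1/3}(\beta_{\mathcal J}-1)\to B_c\quad\text{in law}.$$

(c) As $b\to+\infty$,
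$$\log\mathbb P(B_c<-b)=-\tfrac23(b+\sqrt c)^3+O(b),\tag{3}$$
$$\log\mathbb P(B_c>b)=-(1+o(1))\frac{b^4\log b}{6c^2}.\tag{4}$$

**Corollary.** For no $\mu$ and no $\sigma\ne0$ do the distribution functions of $B_c$ and $\mu+\sigma\chi$ agree on a half-line.

Indeed, by [11,12],
$$\log\mathbb P(\chi<-y)=-\frac{y^3}{24}-\frac{y^{3/2}}{3\sqrt2}+O(\log y),\qquad \log\mathbb P(\chi>y)\sim-\tfrac23y^{3/2}.\tag{5}$$
Neither tail matches (4). The second has the wrong exponent for (3). The first contains a term of order $y^{3/2}$, which no affine change removes and which (3) excludes.

By convergence of types, every nondegenerate limit of a centered and rescaled $\beta_{\mathcal J}$ is an affine image of $B_c$. The Corollary therefore covers the standardization by mean and variance used in [4].

The rest of the Letter proves the Theorem. Constants $C$ may change from line to line.

*Airy Process* - Let $W$ be a GOE matrix with off-diagonal variance $1/N$ and eigenvalues $\lambda_1>\dots>\lambda_N$. Write
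$$a_k^N=N^{2/3}(2-\lambda_k),\qquad G^N(z)=\sum_k\frac1{z+a_k^N}-N^{1/3},$$
$$\mathcal N(x)=\#\{k:a_k\le x\},\qquad \bar{\mathcal N}(x)=\frac2{3\pi}x_+^{3/2}.$$
The notation $X\prec Y$, or $X=O_\prec(Y)$, means that for every $\delta>0$ we have $|X|\le N^\delta Y$ outside an event of probability smaller than any power of $N$. We use three known results.

- **(R1)** [12] The $a_k^N$ converge jointly in law to the $a_k$. The variable $\mathcal N(x)$ has the law of the number of positive zeros of the solution of $d\psi'=(t-x)\psi\,dt+2\psi\,dw_t$ with $\psi(0)=0$, $\psi'(0)=1$. Here $w$ is a Brownian motion.
- **(R2)** The optimal local law [13], applied at $2+iyN^{-2/3}$, gives $\limsup_N\mathbb E|G^N(iy)+\sqrt{iy}|^2\le C/y^2$ for $y>0$.
- **(R3)** [14] Each $\lambda_k$ lies within $O_\prec(N^{-2/3}\min(k,N+1-k)^{-1/3})$ of its semicircle quantile.

Let $G_{>n}=G-\sum_{k\le n}r_k$ and $D_{>n}=\exp\int G_{>n}$. On $z>-a_{n+1}$ the function $G_{>n}$ decreases, so $D_{>n}$ is log-concave. The next lemma collects auxiliary facts. See [15] for related counting estimates and conditional laws.

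**Lemma 1.**

(i) $\mathbb P(a_n\le-y)\le\mathbb P(\chi\ge y)^n$.

(ii) The variable $M=\sup_x|\mathcal N(x)-\bar{\mathcal N}(x)|/\log(e+x_+)$ satisfies $\mathbb P(M>m)\le Ce^{-m^2/C}$.

(iii) Jointly with the points, $G^N\to G$ in law, locally uniformly away from the poles.

(iv) Given $(a_k)_{k>n}$, the first $n$ points have density proportional to $\prod_{i<j\le n}(a_j-a_i)\prod_{i\le n}D_{>n}(-a_i)$ on $a_1<\dots<a_n<a_{n+1}$.

*Proof.* After a zero of $\psi$ at time $t$, the number of further zeros is a fresh copy of $\mathcal N(x-t)\le\mathcal N(x)$. The strong Markov property gives (i).

For (ii), take $x\ge0$, $\ell\ge1$ and $\kappa(t)^2=\max(x-t,\ell)$. Define a continuous phase by $\cot\theta=\psi'/(\kappa\psi)$ and $\theta(0)=0$, so that $\lfloor\theta/\pi\rfloor$ counts the zeros. Itô's formula gives
$$d\theta=\Big[\kappa\cos^2\theta+\frac{x-t}\kappa\sin^2\theta+\frac{\kappa'}\kappa\sin\theta\cos\theta+\frac4{\kappa^2}\sin^3\theta\cos\theta\Big]dt-\frac2\kappa\sin^2\theta\,dw .$$
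On $[0,x+\ell]$ the first two terms integrate to $\frac23x^{3/2}+O(\ell^{3/2})$. The remaining drift and the quadratic variation are $O(\log(e+x))$. By Sturm interlacing, the number of later zeros is at most one plus a copy of $\mathcal N(-\ell)$. By (i) and (5), $\mathbb P(\mathcal N(-\ell)\ge j)\le e^{-j\ell^{3/2}/C}$.

Choose $\ell^{3/2}$ to be a small multiple of $n$. The exponential martingale inequality then gives
$$\mathbb P(|\mathcal N(x)-\bar{\mathcal N}(x)|>n)\le Ce^{-n^2/[C\log(e+x)]}\qquad\text{for }n\ge C\log(e+x).$$
Put $n=m\log(e+x)$ and sum over the $x\ge0$ at which $\bar{\mathcal N}(x)$ is an integer. Monotonicity of $\mathcal N$ gives (ii).

By (ii) and integration by parts, $G$ exists and
$$G(z)=\int_0^\infty\frac{\mathcal N(y-z)-\bar{\mathcal N}(y)}{y^2}\,dy=-\sqrt z+\int\frac{\mathcal N(x)-\bar{\mathcal N}(x)}{(x+z)^2}\,dx .\tag{6}$$
The first form holds for real $z>-a_1$, and the second off $(-\infty,\max(0,-a_1)]$. For $G_{>n}$, replace $\mathcal N$ by $(\mathcal N-n)_+$ and $a_1$ by $a_{n+1}$.

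The functions $-G^N$ are Herglotz functions, and they are tight by (R2). By (R1), a subsequential limit has the same spectral measure as $-G$, so it differs from $-G$ by an affine function. Letting $y\to\infty$ in (R2) and (6) shows that this function vanishes. Vitali's theorem extends the convergence across the real axis away from the poles. This proves (iii).

At finite $N$, the GOE eigenvalue density gives (iv) with a log-concave weight whose logarithmic derivative is $G^N_{>n}(z)-z/(2N^{1/3})$. Couple the matrices so that (iii) holds almost surely. Since $G_{>n}(z)<0$ for large $z$, log-concavity provides an exponentially decaying majorant for the weights. The conditional laws therefore converge in total variation, which proves (iv). ∎

*Spherical Model* - Replace the cube by the sphere $|S|^2=N$, with weight $e^{\beta S\cdot WS/2}$ [16]. A superscript $s$ marks this model. Put $\beta=1+bN^{-1/3}$, and let $g_k$ be $\sqrt\beta N^{-1/3}$ times the $k$th eigen-coordinate of $S$. Then $g$ has weight $\exp(-\frac12\sum_k a_k^Ng_k^2)$ on the sphere $|g|^2=N^{1/3}+b$.

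Let $f^N(b)$ be the convolution of the $N$ functions $t^{-1/2}e^{-a_k^Nt/2}1_{t>0}$, evaluated at $N^{1/3}+b$. Its Laplace transform in this argument, with kernel $e^{-zt/2}$, is proportional to $\prod_k(z+a_k^N)^{-1/2}$. Hence (2), formed with $G^N$, gives $f^N$ up to a constant, together with
$$m_k^N=\langle g_k^2\rangle^s,\qquad Q^N(b)=\beta^2N^{2/3}\langle q^2\rangle^s_\beta .\tag{7}$$

On the line $z=z_0+iy$ we have $|D|^{-1/2}\propto\prod_k(1+y^2r_k(z_0)^2)^{-1/4}$. For the Airy points this decays at least as fast as $e^{-|y|^{3/2}/C}$, so $f$ and $fm_k$ are entire.

Moreover, $e^{-z_0b/2}f(b)$ is proportional to the density of $G(z_0)+\sum_kr_k(z_0)(\omega_k^2-1)$, where the $\omega_k$ are independent standard Gaussians. This density is positive everywhere. Indeed, the sum over $k\ge2$ is unbounded below because $\sum r_k=\infty$, and $\omega_1^2$ has a positive density on $(0,\infty)$. Since $|m_k|\le Cr_k(z_0)$ locally uniformly in $b$, the function $Q$ is analytic.

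Under the almost sure coupling, the first ten factors of the product dominate the finite-$N$ integrands. Also $\sum_k r_k^N(z_0)^2\to\sum_k r_k(z_0)^2$ by Lemma 1(iii). Therefore $m_k^N$, $Q^N$ and $\zeta^N=2(f^N)'/f^N$ converge locally uniformly to $m_k$, $Q$ and $\zeta=2f'/f$. In both settings, (2) gives
$$2m_k'=1-(a_k+\zeta)m_k.\tag{8}$$

**Lemma 2.**

(i) $Q^N$ and $Q$ are nondecreasing.

(ii) Every $z>\chi$ equals $\zeta(b)$ for some $b$. Whenever $z=\zeta(b)>\chi$, we have $\zeta\ge z$ on $(-\infty,b]$, and
$$m_k(b)\le r_k(z),\qquad\sum_k[r_k(z)-m_k(b)]\le2r_1(z),\qquad0\le G(z)-b\le2r_1(z).$$
In particular $Q(b)\le-G'(z)$.

(iii) If $Q(b)\le c$, there is $z\ge\chi+1/(2\sqrt c)$ such that
$$G(z)\ge b-4\sqrt c,\qquad\sum_{k\le n}r_k(z)\le\sqrt{nc}+4\sqrt c\quad\text{for all }n.$$

The same statements hold for the sequence with $a_1$ removed.

*Proof.* We first work at finite $N$ and omit the superscript. We claim that $\zeta$ is quasi-convex, meaning that its sublevel sets are intervals. We use a factorization familiar from the theory of bell-shaped densities [17]. Let
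$$\hat h(z)=\prod_k(z+a_k)^{-1/2}\prod_{k=3,5,\dots}(z+a_k).$$
This function is positive for $z>-a_1$ and vanishes at infinity. For $\operatorname{Im}z>0$ the angles $\theta_k=\arg(z+a_k)$ decrease with $k$, so
$$-\arg\hat h=\tfrac12\theta_1+\tfrac12(\theta_2-\theta_3+\theta_4-\cdots)\in(0,\pi).$$
Thus $\hat h$ is a Stieltjes function, and its inverse Laplace transform $h$ is a positive mixture of exponentials. In particular $h'/h$ is nondecreasing. We obtain $f$ from $h$ by successive convolutions with exponentials.

Each such convolution preserves quasi-convexity of the logarithmic derivative. To see this, let $F=h*e^{-at/2}$, $u=F'/F+a/2=h/F>0$ and $v=h'/h+a/2$. Then $u'=u(v-u)$, and $u$ is unbounded near $0$ because $F(0+)=0$. If $u$ is not quasi-convex, there are therefore $t_1<t_2<t_3$ with
$$u'(t_1)=u'(t_2)=0>u'(t_3),\qquad u(t_1)<u(t_2),\qquad u(t_3)\le u(t_2).$$
These relations give $v(t_2)>\max(v(t_1),v(t_3))$, so $v$ is not quasi-convex either. The claim follows.

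The Laplace transform gives $m_k(b)=\frac12\int e^{-a_kt/2}f(b-t)\,dt/f(b)$, with $0<t<N^{1/3}+b$. So $m_k$ decreases with $k$, and
$$4m_k'(b)=\int e^{-a_kt/2}\,\frac{f(b-t)}{f(b)}\,[\zeta(b-t)-\zeta(b)]\,dt.\tag{9}$$
By quasi-convexity, the bracket is nonpositive up to some $t_0$ and positive afterwards. Hence $e^{a_kt_0/2}m_k'$ is nonincreasing in $k$. Since $\sum_km_k'=1$, there is $k_0\ge1$ such that $m_k'\ge0$ exactly for $k\le k_0$. It follows that
$$Q'=2\sum_km_km_k'\ge2m_{k_0}\sum_km_k'>0.$$

Suppose now that $z=\zeta(b)>-a_1$. The Laplace transform of $f$ converges on $(-a_1,\infty)$, so $\zeta$ falls below $z$ somewhere to the right of $b$. By quasi-convexity, $\zeta\ge z$ to the left of $b$. Then (9) gives $m_k'\ge0$ for all $k$, and (8) reads $r_k-m_k=2r_km_k'$. The inequalities in (ii) follow from $\sum m_k'=1$ and $\sum m_k=N^{1/3}+b$.

Monotonicity and these inequalities pass to the limit. There, $\zeta=z$ at a maximum of the density $e^{-zb/2}f(b)$. This proves (i) and (ii).

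For (iii), note that $0<m_1\le\sqrt c$ on $[b-4\sqrt c,b]$. If $\zeta<\chi+1/(2\sqrt c)$ throughout this interval, (8) gives $m_1'>1/4$ on it, which is impossible. Choose a point of the interval where $\zeta\ge\chi+1/(2\sqrt c)$, and apply (ii) and the Cauchy-Schwarz inequality there.

The whole argument applies equally to $(a_k)_{k\ge2}$. ∎

By (ii), $\inf Q\le-G'(z)$, which tends to $0$ as $z\to\infty$. By (iii), $Q(b)\le c$ forces $b\le G(\chi+1/(2\sqrt c))+4\sqrt c$, so $Q$ is unbounded. A nonconstant monotone analytic function is strictly monotone. This proves part (a).

*Sherrington-Kirkpatrick Model: Gaussian Couplings* - Take $J_{ij}=W_{ij}$. The diagonal of $W$ does not affect the Ising Gibbs measure. Let $Z$ and $Z^s$ be the uniform averages of $e^{\beta S\cdot WS/2}$ over the cube and the sphere. Fix $K>0$, and put $\beta_+=1+KN^{-1/3}$ and $\tau=\max(1-\beta,N^{-1/3})$.

**Lemma 3.** With probability $1-O(N^{-1/8})$, both $Z/Z^s$ and $\langle q^2\rangle/\langle q^2\rangle^s$ equal $1+O(N^{-1/100})$, simultaneously for all $\beta\in[0,\beta_+]$.

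*Proof. Step 1: spherical bounds.* We show that, uniformly in $\beta\in[0,\beta_+]$ and $r\in[0,1]$,
$$\log Z^s=\frac{N\beta^2}4+O_\prec(1),\qquad\langle1_{|q|\ge r}\rangle^s\le e^{O_\prec(1)-N(r^3+\tau r^2)/C}.\tag{10}$$

For $0\le u\le3$ put $\gamma=1+\beta^2+u$ and
$$\Psi(u)=\gamma-1-\int\log(\gamma-\beta\lambda)\,\rho_{\rm sc}(d\lambda),$$
where $\rho_{\rm sc}$ is the semicircle law. Then $\Psi(0)=\beta^2/2+O((\beta-1)_+^3)$ and $\Psi'=1-2/(\gamma+\sqrt{\gamma^2-4\beta^2})\ge0$. Integrating,
$$|\Psi(u)-\beta^2/2|\le C/N+C\min(u^{3/2},u^2/\tau).$$
Let $u\ge u_0=N^{-2/3+2\delta}$, with $\delta$ arbitrarily small. By (R3), $\log\det(\gamma-\beta W)$ and $\operatorname{tr}(\gamma-\beta W)^{-j}$ differ from their semicircle values by $O_\prec(1)$ and $O_\prec(u^{-j})$, respectively.

For $0\le t\le1$ take $u=u_0+t$. Consider the Gaussian integral over $x^1,x^2\in\mathbb R^N$ of
$$\exp\Big[-\tfrac12\sum_{a=1,2}x^a\cdot(\gamma-\beta W)x^a+t\,x^1\cdot x^2\Big].$$
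Restrict it to the shells $N\le|x^a|^2\le N+1$, on which radial projection changes the exponent by $O(1)$. This gives
$$\log[(Z^s)^2\langle e^{tNq}\rangle^s]\le\tfrac N2[\Psi(u_0)+\Psi(u_0+2t)]+O_\prec(1).\tag{11}$$
At $t=0$ this is the upper bound on $Z^s$, since $Nu_0^{3/2}=N^{3\delta}$.

For the lower bound, first take $\beta=\beta_+$ and $u=u_0$. Let $x$ be a centered Gaussian vector with covariance $(\gamma-\beta W)^{-1}$, written in the eigenbasis. The deficit $N-\sum_{k\ge2}x_k^2$ has a positive mean of order $N\sqrt{u_0}$ and variance $O(N/\sqrt{u_0})$. It is thus positive and of order $N\sqrt{u_0}$ with probability at least $1/2$.

The variance of $x_1$ is of order $1/u_0$. So the density of $|x|^2$ at $N$ is at least $e^{-CN^{3\delta}}$. That density is also at most $\det(\gamma-\beta W)^{1/2}e^{-N(\gamma-1)/2}Z^s$. This proves the lower bound at $\beta_+$.

For smaller $\beta$, realize $\beta_+W$ in law as $\beta W+(\beta_+^2-\beta^2)^{1/2}W'$, with $W'$ an independent copy. Then $Y_\beta=e^{-N\beta^2/4}Z^s$ is the conditional mean of a copy of $Y_{\beta_+}$. The conditional Markov inequality gives $\mathbb P(Y_\beta<y)\le2\mathbb P(Y_{\beta_+}<2y)$. A polynomially fine net makes the bound uniform in $\beta$.

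The second bound in (10) now follows from (11) by Chernoff's inequality, with $t$ a small multiple of $\max(r^2,\tau r)$.

*Step 2: one temperature.* We use the second-moment identities of [6,7], conditionally on the eigenvalues. Let $\mathbb E_O$ denote the average over eigenvectors. Put $X=Z/Z^s$, and let $\Gamma=\langle SS^T\rangle/N$, written in the eigenbasis. Its Frobenius norm satisfies $\|\Gamma\|^2=\langle q^2\rangle\ge1/N$, and likewise for $\Gamma^s$. We have $\mathbb E_OX=1$ and $\mathbb E_OX\Gamma=\Gamma^s$. Hence
$$\mathbb E_O(X-1)^2=\mathbb E_OX^2-1,\qquad\mathbb E_O\|X\Gamma-\Gamma^s\|^2=\mathbb E_OX^2\langle q^2\rangle-\langle q^2\rangle^s.\tag{12}$$

Let $P_0$ and $p_0$ be the overlap mass function on the cube and the overlap density on the sphere, both at $\beta=0$. For any function $A$,
$$\mathbb E_OX^2\langle A(q)\rangle=\sum_qP_0\,\mathcal K\,A,\qquad\langle A(q)\rangle^s=\int p_0\,\mathcal K\,A\,dq,$$
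$$\mathcal K(q)=(Z^s)^{-2}\,\mathbb E_O\exp\Big\{\frac{\beta N}2[(1+q)W_{11}+(1-q)W_{22}]\Big\}.$$
The kernel $\mathcal K$ is log-convex.

Fix a small $r_0>0$. Since $P_0(q)\le e^{-N(q^2/2+q^4/12)}$,
$$\mathbb EZ^2\langle1_{|q|>r_0}\rangle=e^{N\beta^2/2}\sum_{|q|>r_0}P_0(q)e^{N\beta^2q^2/2}\le e^{N\beta^2/2-N/C}.$$
By Markov's inequality and (10), the terms with $|q|>r_0$ are exponentially small.

For $|q|\le r_0$, Stirling's formula gives $P_0\le(2/N)\,p_0\,e^{C(Nq^4+1/N)}$. The density $p=p_0\mathcal K$ satisfies $(\log p)''\ge-CN$ near such $q$. Therefore
$$p(q)\le e^{C/N}\sqrt{p(q+v)\,p(q-v)}\qquad\text{for }|v|\le1/N.$$
Use $q^2=(q+v)(q-v)+v^2$ and the arithmetic-geometric mean inequality, and average over $v$. For $A=1$ and $A=q^2$ we obtain
$$\sum_{|q|\le r_0}P_0\mathcal KA\le\big\langle(A+N^{-2})\,e^{C(Nq^4+1/N)}\,1_{|q|\le2r_0}\big\rangle^s.\tag{13}$$

For small $r_0$, the cubic decay in (10) dominates the factor $e^{CNq^4}$. So the range $|q|>N^\delta(N\tau)^{-1/2}$ contributes less than any power of $N$. On the remaining range, $Nq^4\le N^{4\delta}/(N\tau^2)$. By (12),
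$$\mathbb E_O(X-1)^2+\frac{\mathbb E_O\|X\Gamma-\Gamma^s\|^2}{\|\Gamma^s\|^2}\prec\frac1{N\tau^2}.\tag{14}$$
The same comparison shows, for all fixed $\delta,j>0$, that
$$\mathbb E_OX^2\langle1_{N^{2/3}q^2>N^\delta}\rangle\prec N^{-j}.\tag{15}$$

*Step 3: all temperatures.* Now set $\delta=1/100$, and take a grid in $[0,\beta_+]$ with mesh of order $N^{-1/2-\delta}$. The sum of $1/(N\tau^2)$ over the grid is $O(N^{-1/6+\delta})$. By (14) and Chebyshev's inequality, both ratios are $1+O(N^{-\delta})$ at every grid point, except with probability $O(N^{-1/6+4\delta})=O(N^{-1/8})$.

The functions $\log Z$ and $\log(Z^2\langle q^2\rangle)$ are convex in $\beta$. Their spherical counterparts have second derivatives $O_\prec(N)$. To see this, apply the first estimate of (10) at $\beta\pm N^{-1/2}$, using the symmetry $W\to-W$ or a larger $K$ at the endpoints. It gives
$$\big\langle\exp[\pm(S\cdot WS-N\beta)/(2\sqrt N)]\big\rangle^s\le e^{O_\prec(1)}.$$
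So the energy has variance $O_\prec(N)$. This remains true after tilting two replicas by $q^2/\langle q^2\rangle^s\le N$.

Thus each logarithmic difference $d(\beta)$ between the two models satisfies $d''\ge-N^{1+\delta}$, and $d=O(N^{-\delta})$ on the grid. Interpolation bounds $d$ from above on each grid interval. Extrapolation from an adjacent interval bounds it from below. Both bounds are $O(N^{-\delta})$. ∎

Lemma 3 and (7) give the convergence of the process in part (b). To locate the first crossing, set
$$Q_N^*(b)=\max\{Q_N(\beta):0\le\beta\le1+bN^{-1/3}\}.$$
For $\beta\le1-\varepsilon$, (10) gives $N^{2/3}\langle q^2\rangle^s\prec N^{-1/3}$. For the remaining $\beta$, Lemma 2(i) gives $N^{2/3}\langle q^2\rangle^s\le(1-\varepsilon)^{-2}Q^N(b)$. Hence $Q_N^*(b)\to Q(b)$ in law.

The events $\{N^{1/3}(\beta_{\mathcal J}-1)\le b\}$ and $\{Q_N^*(b)\ge c_N\}$ coincide. Every limit point of their probability therefore lies between $\mathbb P(B_c<b)$ and $\mathbb P(B_c\le b)$. This proves part (b) for Gaussian couplings.

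*Sherrington-Kirkpatrick Model: General Couplings* - It suffices to show that the maxima and minima of $Q_N$ over finitely many subintervals of $[0,\beta_+]$ have the same joint limit law as in the Gaussian case. This transfers $Q_N^*(b)$, the finite-dimensional laws, and the oscillation bounds needed for tightness.

We combine the interpolation of [9], which builds on work of Talagrand and of Y.-T. Chen, with a smooth maximum as in [18]. Let $\delta=1/100$, and take a grid of mesh $N^{-3}$. This is fine enough because $|Q_N'|\le CN^{1/6}\sum|\xi_{ij}|$. Define
$$A=\min(N^{2/3}q^2,N^\delta),\qquad T=N\sum_\beta\langle1_{N^{2/3}q^2>N^\delta}\rangle_\beta,\qquad F=\frac1\lambda\log\sum_\beta e^{\lambda\langle A\rangle_\beta}.$$
The sum in $T$ runs over the whole grid, the sum in $F$ runs over one subinterval, and $\lambda=\pm N^\delta$. When $T\le1$, $F$ is within $o(1)$ of the maximum or minimum of $Q_N$ over those grid points.

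Draw each coupling independently from the given law with probability $s$, and from the Gaussian law otherwise. The $s$-derivative of an expectation is the sum, over edges, of the effect of exchanging the two laws on that edge. In a Taylor expansion in $J_{ij}$, the terms through third order cancel. Write $\partial=\partial/\partial J_{ij}$.

Since $T$ is a sum of averages of nonnegative observables, $|\partial^kT|\le C_kT$. The same inequality holds for $\Phi_0=T/(1+T)$. Each edge then contributes at most $CN^{-2}\mathbb E\Phi_0$, so $|\frac d{ds}\mathbb E\Phi_0|\le C\mathbb E\Phi_0$. At $s=0$, Lemma 3 and (15) give $\mathbb E\Phi_0=O(N^{-1/8})$. By Gronwall's inequality,
$$\mathbb P(T>1)=O(N^{-1/8})\quad\text{uniformly in }s.\tag{16}$$

Let $\Phi$ be a smooth function, with bounded derivatives, of finitely many variables $F$. Then $|\partial^5\Phi|\le CN^{9\delta}$, and therefore
$$\Big|\frac d{ds}\mathbb E\Phi\Big|\le\frac C{N^2}\sum_{i<j}\mathbb E|\partial^4\Phi|+CN^{9\delta-1/2}.$$
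The chain rule gives
$$|\partial^4\Phi|\le CN^{6\delta}\sum_\beta w_\beta\max_{1\le k\le4}|\partial^k\langle A\rangle_\beta|.$$
Here the $w_\beta$ are sums of the normalized weights $e^{\lambda\langle A\rangle_\beta}$. They have bounded total mass and do not depend on the edge.

Put $\bar A=A-\langle A\rangle$ and $\sigma_a=S_i^aS_j^a$. Increasing $J_{ij}$ by $x$ changes $\langle A\rangle$ by
$$\frac{2t\langle\bar A\sigma_1\rangle+t^2\langle\bar A\sigma_1\sigma_2\rangle}{(1+t\langle\sigma_1\rangle)^2},\qquad t=\tanh\beta x .$$
Hence $|\partial^k\langle A\rangle|\le C(|\langle\bar A\sigma_1\rangle|+|\langle\bar A\sigma_1\sigma_2\rangle|)$. Writing the squares with four replicas gives
$$\frac1{N^2}\sum_{i,j}\langle\bar A\sigma_1\rangle^2\le N^{2\delta}\langle q^2\rangle,\qquad\frac1{N^2}\sum_{i,j}\langle\bar A\sigma_1\sigma_2\rangle^2\le\frac{N^{2\delta}}{N^2}\sum_{i,j}\langle S_iS_j\rangle^4\le N^{2\delta}\langle q^2\rangle .$$
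When $T\le1$, we have $\langle q^2\rangle\le2N^{\delta-2/3}$ on the whole grid. With (16), this yields
$$\Big|\frac d{ds}\mathbb E\Phi\Big|\le CN^{7\delta}(N^{\delta/2-1/3}+N^{-1/8})+CN^{9\delta-1/2}\to0.$$
This completes part (b).

*High-Temperature Tail* - Condition on $(a_k)_{k\ge2}$, and mark the quantities built from this sequence with a tilde. Put $u=\max(0,-a_2)$ and $M_1=1+\tilde M\le M+2$. By (6),
$$|\tilde G(z)+\sqrt z|\le CM_1\frac{\log(e+z)}{z-u}\qquad\text{for }z\ge u+1.\tag{17}$$
We may assume that $M_1\le b^{7/4}$ and $u\le\frac34b^2$. By Lemma 1 and (5), the complementary event has probability at most $e^{-0.8b^3}$ for large $b$. Set
$$\eta=b^{-1}+M_1b^{-2}\log b=o(1).$$

For $z\ge\frac78b^2$, (6) and (17) give $\tilde G(z)=-\sqrt z+O(\eta)$, $r_2(z)=O(b^{-2})$ and $\tilde G'(z)=O(1/b)$. By Lemma 2(ii), $\tilde\zeta$ takes the value $\frac78b^2$ to the right of $-b$, so it is at least that large on $(-\infty,-b]$. The same lemma then gives, uniformly in $t\ge0$,
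$$\tilde\zeta(-b-t)=(b+t+O(\eta))^2,\qquad\tilde Q(-b-t)=O(1/b).\tag{18}$$

Since $D\propto(z-\chi)\tilde D$, the function $f$ is proportional to the convolution of $\tilde f$ with $t^{-1/2}e^{\chi t/2}$. Let $\mathsf E$ denote the mean for the density proportional to
$$t^{-1/2}e^{\chi t/2}\tilde f(-b-t),\qquad t>0.$$
Then $m_1(-b)=\mathsf Et$, and $m_k(-b)=\mathsf E\tilde m_k(-b-t)$ for $k\ge2$. By Jensen's inequality and (18),
$$Q(-b)=(\mathsf Et)^2+O(1/b),$$
uniformly in $\chi$.

By (18) and monotone likelihood ratios, $\mathsf Et$ lies between the means of the two densities proportional to
$$t^{-1/2}\exp\big[-\tfrac12\sqrt\chi\,(t-\theta)^2-\tfrac16(t-\theta)^3\big],\qquad\theta=\sqrt\chi-b\pm C\eta .$$
For $\theta$ in a compact subset of $(0,\infty)$, Laplace's method gives the mean $\theta+O(1/b)$. Also $\mathsf Et$ increases with $\chi$. Consequently, with $y_\pm=(b+\sqrt c\pm C\eta)^2$ for a large enough $C$,
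$$\chi>y_+\ \Longrightarrow\ B_c<-b\ \Longrightarrow\ \chi>y_- .\tag{19}$$

By Lemma 1(iv), the conditional density of $\chi$ is proportional to $\tilde D$ on $(-a_2,\infty)$. Integrating (17) gives
$$\log\frac{\int_{y_\pm}^\infty\tilde D}{\tilde D(u+1)}=-\tfrac23(b+\sqrt c)^3+\tfrac23u^{3/2}+O(b+M_1\log^2b).\tag{20}$$

For the upper bound, restrict the normalizing integral to $[u+1,u+2]$. By (17), it is at least $\tilde D(u+1)e^{-C(b+M_1\log b)}$. Lemma 1(i) and (5) give $\mathbb Ee^{u^{3/2}}<\infty$. Hölder's inequality and Lemma 1(ii) then give
$$\mathbb E\exp\big(\tfrac23u^{3/2}+CM_1\log^2b\big)\le e^{C\log^4b}.$$
With (19) and (20), this is the upper bound in (3).

For the lower bound, restrict to a fixed event of positive probability on which $u$, $M_1$ and $\int_{-a_2}^\infty\tilde D/\tilde D(u+1)$ are bounded. Then (19) and (20) give the matching estimate. This proves (3).

*Low-Temperature Tail* - This tail comes from a cluster of about $b^2/c$ eigenvalues. Its cost has the $n^2\log n$ form known for overcrowding in the bulk [19]. Fix a small $\varepsilon>0$.

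For the upper bound, set
$$n=\lfloor(1-\varepsilon)b^2/c\rfloor,\qquad L=b^{1+2\varepsilon},\qquad R=b^{4/3+\varepsilon}.$$
By Lemma 1, we have $M\le b^{2+\varepsilon}$ and $a_{n+1}\ge-R$, except with probability $O(e^{-b^{4+\varepsilon}})$. On this event $a_1\le R$, and the second form of (6) gives $G_{>n}(2R)\ge-C\sqrt R$.

Suppose that $B_c>b$. Take $z$ from Lemma 2(iii), so that $z>-a_1\ge-R$, and let $n_0=\mathcal N(L-z)$. The first form of (6) gives
$$G_{>n_0}(z)\le\int_L^\infty\frac{\mathcal N(y+R)-\bar{\mathcal N}(y)}{y^2}\,dy\le C\,\frac{R^{3/2}+M\log b}L+\frac{CR}{\sqrt L}=o(b).$$
Lemma 2(iii) now yields $b\le\sqrt{n_0c}+o(b)$. Thus $n_0\ge n+1$, and so $a_{n+1}-a_1\le L$.

Condition on $(a_k)_{k>n}$, subject to $a_{n+1}\ge-R$ and $G_{>n}(2R)\ge-C\sqrt R$. On the set where $a_{n+1}-a_1\le L$, multiply each distance $a_{n+1}-a_i$, $i\le n$, by $\rho=b^{1/3-3\varepsilon}$. In Lemma 1(iv), the Vandermonde factor and the Jacobian together gain $\rho^{n(n+1)/2}$.

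The arguments of $D_{>n}$ stay below $2R$, where $G_{>n}\ge-C\sqrt R$. So the product of the weights loses at most a factor $e^{Cn\rho L\sqrt R}\le e^{Cb^4}$. The image set has conditional probability at most one. Hence
$$\mathbb P(B_c>b)\le\rho^{-n(n+1)/2}e^{Cb^4}+O(e^{-b^{4+\varepsilon}}).\tag{21}$$

For the lower bound, take instead
$$n=\lceil(1+3\varepsilon)b^2/c\rceil,\qquad z=(1+2\varepsilon)b/c,\qquad\rho=b^{1/3+\varepsilon}.$$
With probability at least $1/2$, both $M$ and $|a_1|$ are bounded by a fixed constant. On this event $|a_i|\le Cn^{2/3}$ for $i\le n$, and $a_k$ is positive and of order $k^{2/3}$ for $k>n$. Together with (6), this gives
$$|G_{>n}|\le Cn^{1/3},\qquad|G_{>n}'|\le Cn^{-1/3}\qquad\text{on }[-z,z].$$

Replace $a_i$ by $a_i/\rho$ for all $i\le n$. By log-concavity, each weight $D_{>n}(-a_i)$ loses at most a factor $e^{Cn}$. So the image event has probability at least $\frac12\rho^{-n(n+1)/2}e^{-Cn^2}$.

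On the image event, the first $n$ points are $o(z)$. Therefore
$$G(z)-2r_1(z)=(1+o(1))\frac nz>b,\qquad-G'(z)=(1+o(1))\frac n{z^2}<c .$$
By Lemma 2(ii), $Q(b')<c$ for some $b'>b$, so $B_c>b$. Hence
$$\mathbb P(B_c>b)\ge\tfrac12\rho^{-n(n+1)/2}e^{-Cn^2}.\tag{22}$$
Letting $\varepsilon\to0$ in (21) and (22) gives (4). This completes the proof of the Theorem.

*Conclusions* - We have identified the limit law of the pseudo-critical point (1) of the SK model. The scale $N^{-1/3}$ and the independence of the coupling distribution, both observed in [4], are confirmed. The proposed TW shape is not the limit.

The TW variable still governs the high-temperature tail, but through its square root: (19) says that $B_c\simeq\sqrt c-\sqrt\chi$ there. This produces a cubic exponent, which is also the exponent of the short TW tail and may explain the quality of the numerical fit. The low-temperature tail involves a growing number of eigenvalues and is thinner than either TW tail.

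Several questions remain open. We have proved convergence in law, and convergence of the rescaled variance would require bounds on rare samples whose crossing lies far outside the critical window. Formula (2) could be evaluated numerically and compared with the data of [4,5]. Finally, our method relies on the rotational invariance of the GOE, so it does not decide the Gumbel law proposed in [4] for the Edwards-Anderson model.
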